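\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\D}{\mathbf D}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\newcommand{\head}[1]{\vskip 3mm\noindent{\bf\underline{#1}}\quad}
\newcommand{\eop}{\hfill$\Box$\vskip 3mm}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\Large\bf Complete Noncompact K\"ahler Manifolds with Positive Ricci
Curvature and Finite Chern Number}
\vskip 12mm {\large\bf Abstract}
\end{center}

We prove that a complete noncompact K\"ahler manifold with positive and bounded
Ricci curvature and finite analytic Chern number $c_1(M)^n$ is biholomorphic to a
quasi--projective variety if and only if its even Betti numbers are finite. This
extends a theorem of Chen and Zhu from sectional curvature to Ricci curvature in
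every dimension. No curvature decay, volume growth or injectivity radius condition
is imposed, and the Ricci curvature may even be unbounded at a controlled rate.

\section*{\S1. Introduction}
\setcounter{section}{1}\setcounter{equation}{0}

By Kodaira's embedding theorem, a compact K\"ahler manifold of positive Ricci
curvature is projective algebraic. Yau proposed a counterpart for open manifolds.
Here and below, a Zariski open subset of a complex manifold is the complement of a
closed analytic subset.

\head{Conjecture}(Yau \cite{Y}, Problem 71)\quad A complete K\"ahler manifold of
positive Ricci curvature is biholomorphic to a Zariski open subset of a compact
K\"ahler manifold.
\vskip 3mm

Let $(M,\omega)$ be such a manifold, of complex dimension $n$ and with Ricci form
$Ric$. Mok \cite{Mo2} proved that $M$ is quasi--projective if the analytic Chern
number $\int_MRic^n$ is finite, the volume growth is maximal and the curvature
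decays quadratically. G. Liu \cite{L} later removed the first of these three
assumptions. To \cite{T} allowed nonmaximal volume growth, for manifolds of finite
topological type and finite Chern number, under conditions on the decay of the
scalar curvature and on the bisectional curvature. Chen and Zhu dispensed with
decay and volume growth at the price of a much stronger positivity.

\head{Theorem}(Chen--Zhu \cite{CZ})\quad If a complete noncompact K\"ahler manifold
has positive and bounded sectional curvature and $\int_MRic^n<+\infty$, then it is
quasi--projective. When $n=2$ it is biholomorphic to $\C^2$.
\vskip 3mm

Much more is now known under positivity of this kind. Datar, Pingali and Seshadri
uniformized all complete noncompact K\"ahler surfaces of positive sectional curvature
\cite{DPS1}. They also proved that the Chern number is finite whenever the
sectional, or just the bisectional, curvature is positive \cite{DPS2},
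\cite{DPS3}. A preprint of OpenAI \cite{O} announces that positive bisectional
curvature forces $M\cong\C^n$. None of these results will be used here.

Positive Ricci curvature behaves differently. G. Liu and B. Zhu \cite{LZ} have
disproved the conjecture for $n\geq3$ by an example with $\int_MRic^n=+\infty$.
This leaves the question whether a finite Chern number makes $M$ algebraic when
only the Ricci curvature is controlled. We answer it for manifolds with finite even
Betti numbers, under a growth condition much weaker than boundedness.

Fix $x_0\in M$ and put $r=2+d(x_0,\cdot)$ and $B_T=\{r<T\}$. We call a positive
Ricci curvature {\it moderate} if there are positive constants $C,k,\varepsilon$
such that
$$
\begin{array}{ll}
(a)\quad & \hbox{the scalar curvature is at most } Cr^k,\\[2mm]
(b)\quad & \displaystyle\int_ERic^{n-1}\wedge\omega\leq CT^2\quad
\hbox{for all $T$ and all Borel sets $E\subset B_T$ with }Vol(E)\leq T^\varepsilon .
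\end{array}
$$
Bounded Ricci curvature is moderate. More generally, $(a)$ and $(b)$ hold if the
scalar curvature is $O(r^a)$ with $a<2/(n-1)$. Any polynomial growth is allowed if
$\int_{B_T}Ric^{n-1}\wedge\omega=O(T^2)$, which is the Cohn--Vossen type bound of
degree $n-1$ considered by Yang \cite{Ya}.

\head{Main Theorem}Let $M$ be a connected complete noncompact K\"ahler manifold of
complex dimension $n\geq2$ whose Ricci curvature is positive and moderate (for
instance, positive and bounded). Assume that
$$\int_MRic^n<+\infty .$$
\begin{enumerate}
\item[(1)] $M$ is the union of an increasing sequence of Zariski open subsets, each
biholomorphic to a quasi--projective variety.
\item[(2)] $M$ is biholomorphic to a quasi--projective variety if and only if the
Betti numbers $b_2,b_4,\dots,b_{2n-2}$ are finite. In that case
$M\cong\overline M\setminus D$, where $\overline M$ is a uniruled projective
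manifold, $D$ is a simple normal crossing divisor, and $K_{\overline M}+D$ is not
pseudo--effective.
\item[(3)] If $n=2$ and $H_1(M,\Z)=H_2(M,\Z)=0$, then $M$ is biholomorphic to $\C^2$.
\end{enumerate}

A complete open manifold of positive sectional curvature is diffeomorphic to
Euclidean space, so the Main Theorem contains the theorem of Chen and Zhu. It also
covers manifolds that lie outside the results on positive bisectional curvature.
The product of a Fano manifold with Hamilton's cigar is one, and it shows that
``quasi--projective'' cannot be improved to ``affine''.

The finiteness of the Chern number cannot be dropped when $n\geq3$. The example of
\cite{LZ} is the threefold $\{z_1^2+z_2^2+z_3^2=\sin w\}\subset\C^4$, and its Ricci
curvature is bounded by the estimates in Section 4 of that paper. It has the
homotopy type of an infinite wedge of $3$--spheres, so $b_2=b_4=0$ and yet it is
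not quasi--projective. Products with projective spaces give examples in higher
dimensions. We do not decide whether moderateness can be dropped from the Main
Theorem, or whether its hypotheses already force the Betti numbers to be finite.

The general plan, a Siegel theorem followed by an analysis of the image of a
birational map, is that of Mok \cite{Mo1}, \cite{Mo2}, Demailly \cite{D2},
To \cite{T} and Chen--Zhu \cite{CZ}. The proof in \cite{CZ} uses sectional
curvature to obtain an injectivity radius bound, cut--off functions with bounded
Hessian, Ricci flow estimates, Gauss--Bonnet bounds for curves, and the Stein
property. We have none of these. Instead we prove a B\'ezout estimate for all
plurianticanonical sections of polynomial growth, using only Lipschitz cut--offs.
We then show that the complement of a Jacobian divisor is Stein, although $M$ need
not be. This step is in the spirit of Mok--Yau \cite{MY} and rests on Trudinger's
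inequality on holomorphic discs. Finally, the Ohsawa--Takegoshi theorem, used as in
Demailly \cite{D3}, bounds the inverse of the boundary distance by rational
functions. The idea of detecting the boundary by $L^2$ estimates with such a weight
goes back to \cite{Mo1} and \cite{D2}.

Section 2 treats sections of polynomial growth. Section 3 contains the B\'ezout
estimate and the Stein property. The Main Theorem is proved in Section 4.

\section*{\S2. Plurianticanonical sections of polynomial growth}
\setcounter{section}{2}\setcounter{equation}{0}

From now on $M$ satisfies the hypotheses of the Main Theorem. Let $K$ be the
canonical bundle, so that $K^{-q}$ has curvature form $qRic$. We write
$\triangle f=tr_\omega\ddb f$ and $R=tr_\omega Ric$. The letters $C,c$ denote
positive constants and $m$ denotes a large integer; unless we fix them, they may
change from line to line.

\head{Lemma 2.1}Given two distinct points of $M$, for all large $q$ any $1$--jets
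prescribed at these points are attained by a square--integrable holomorphic section
of $K^{-q}$.

\head{Proof.}This is the standard construction; compare \cite{CZ}, Section 2. Let
$\varphi$ have compact support, equal $(n+1)\log|w|^2$ in coordinates $w$ centered
at each of the two points, and be smooth elsewhere. For large $q$ we have
$(q+1)Ric+\ddb\varphi\geq Ric>0$. Let $s'$ be a smooth compactly supported section
which is holomorphic near the two points and has the given jets. The
Andreotti--Vesentini--H\"ormander theorem, in the form for singular weights on
complete K\"ahler manifolds \cite{D1}, gives $u$ with
$\overline\partial u=\overline\partial s'$ and $\int_M|u|^2e^{-\varphi}<+\infty$.
Then $u$ vanishes to second order at both points, and $s'-u$ is the required
section.\eop

\head{Lemma 2.2}(Li--Schoen \cite{LS})\quad Let $f\geq0$ be smooth, with
$\triangle f\geq-\lambda f$ on the geodesic ball $B(x,\varrho)$, where
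$0\leq\lambda\varrho^2\leq1$. Then
$$f(x)\leq\frac{C(n)}{Vol\,B(x,\varrho)}\int_{B(x,\varrho)}f .$$
\vskip 1mm

This needs only $Ric\geq0$. The case $\lambda>0$ follows from the case $\lambda=0$
on $M\times\R$, after multiplying $f$ by an exponential in the new variable. We
also recall the volume bounds of Bishop--Gromov and of Calabi--Yau:
\begin{equation}\label{vol}
Vol\,B(x,\varrho)\geq c\Big(\frac{\varrho}{r(x)}\Big)^{2n}\ \ (\varrho\leq1),
\qquad Vol\,B(x,T)\geq c(x)\,T\ \ (T\geq1).
\end{equation}

\head{Lemma 2.3}Let $\tau$ be a holomorphic section of $K^{-q}$ or of
$K^{-q}\otimes\Omega^1$, $q\geq0$. Suppose that $\int_M|\tau|^pr^{-m}<+\infty$,
where $p=1$ or $2$. Then $|\tau|^p\leq Cr^{m+2n+nk}$.

\head{Proof.}Since $Ric\geq0$, the Bochner formula gives
$\triangle|\tau|^2\geq|\nabla\tau|^2-qR|\tau|^2$ in both cases. By the
Cauchy--Schwarz inequality, $\triangle\log(|\tau|^2+\epsilon)\geq-qR$ for
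$\epsilon>0$. Hence $f=(|\tau|^2+\epsilon)^{p/2}$ satisfies $\triangle f\geq-qRf$.
By $(a)$ we may apply Lemma 2.2 with $\varrho=c\,r(x)^{-k/2}$. Now let
$\epsilon\to0$ and use (\ref{vol}).\eop

For integers $q\geq0$ and $l\geq1$, let $P_{q,l}$ be the space of holomorphic
sections $s$ of $K^{-q}$ with $|s|=O(r^l)$, and put $P_q=\bigcup_lP_{q,l}$. Since
$P_{q,l}P_{q',l'}\subset P_{q+q',l+l'}$, the set
$${\cal K}=\{\,s/s'\ :\ s,s'\in P_q\hbox{ for some }q,\ s'\not\equiv0\,\}$$
is a field of meromorphic functions. By Lemma 2.3, $P_q$ contains every
square--integrable holomorphic section. So by Lemma 2.1, any two points are
separated by an element of $\cal K$ which is holomorphic at both.

Fix $x\in M$. By Lemma 2.1 there are square--integrable holomorphic sections
$t_0,\dots,t_n$ of some $K^{-q_0}$, $q_0\geq1$, such that $t_0(x)\neq0$ and the
functions $z_i=t_i/t_0$ are local coordinates at $x$. Define
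$$
\alpha_i=t_0\nabla t_i-t_i\nabla t_0=t_0^2dz_i,\qquad
J=\alpha_1\wedge\dots\wedge\alpha_n,\qquad \sigma=t_0J,\qquad U=\{\sigma\neq0\}.
$$
The $\alpha_i$ are holomorphic sections of $K^{-2q_0}\otimes\Omega^1$, while $J$
and $\sigma$ are holomorphic sections of positive powers of $K^{-1}$. The set $U$
is connected and contains $x$, and $z=(z_1,\dots,z_n):U\to\C^n$ is a local
biholomorphism. We keep this notation, and write $\omega_0$ for the Euclidean
K\"ahler form of $\C^n$.

\head{Proposition 2.4}The sections $t_i,\alpha_i,J,\sigma$ have polynomial growth,
and
\begin{equation}\label{metric}
\omega\leq Cr^m|\sigma|^{2-4n}\,z^*\omega_0\qquad\hbox{on }U.
\end{equation}

\head{Proof.}Multiply $\triangle|t_i|^2=|\nabla t_i|^2-q_0R|t_i|^2$ by the square of
a Lipschitz cut--off function and integrate by parts. With $(a)$ this gives
$\int_{B_T}|\nabla t_i|^2\leq CT^k$. Hence $\int_M|\alpha_i|r^{-k-1}<+\infty$, and
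Lemma 2.3 proves the first assertion.

The eigenvalues of $z^*\omega_0$ with respect to $\omega$ have sum and product
\begin{eqnarray*}
\sum|dz_i|^2&=&|J|^4|\sigma|^{-4}\sum|\alpha_i|^2\ \leq\ Cr^m|\sigma|^{-4},\\
|dz_1\wedge\dots\wedge dz_n|^2&=&|\sigma|^2|t_0|^{-4n-2}\ \geq\ cr^{-m}|\sigma|^2 .
\end{eqnarray*}
The least eigenvalue is at least the product divided by the $(n-1)$--th power of
the sum. This gives (\ref{metric}).\eop

\section*{\S3. B\'ezout estimate and pseudoconvexity}
\setcounter{section}{3}\setcounter{equation}{0}

Condition $(b)$ and the finiteness of the Chern number enter only through the next
proposition.

\head{Proposition 3.1}There is a constant $A$, independent of $q$, $l$ and $s$, such
that every nonzero $s\in P_{q,l}$ satisfies
$$\int_{[s=0]}Ric^{n-1}\leq A(q+l),$$
where the zero divisor is counted with multiplicity.

\head{Proof.}In this proof $A$ denotes constants which depend only on $M$ and on a
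fixed nonzero square--integrable section $t\in P_{q_0,l_0}$. The constants $C,c$,
and the meaning of ``large $T$'', may also depend on $s$ and on the number $\kappa$
below.

Let $j$ be the least integer with $j\geq4l/\varepsilon$. Then $s'=t^js$ lies in
$P_{q',l'}$ with $q'+l'\leq A(q+l)$, and it suffices to estimate the divisor of
$s'$. Fix $\kappa>0$ and put $E=\{|s'|>\kappa\}$. On $E\cap B_T$ we have
$|t|^2\geq cT^{-2l/j}\geq cT^{-\varepsilon/2}$. Since $t$ is square--integrable,
$Vol(E\cap B_T)\leq CT^{\varepsilon/2}\leq T^\varepsilon$ for large $T$. By $(b)$,
\begin{equation}\label{E}
\int_{E\cap B_T}Ric^{n-1}\wedge\omega\leq AT^2\qquad\hbox{for large }T.
\end{equation}

Choose a smooth convex function $\gamma$ on $\R$ with $\gamma(y)=0$ for $y\leq0$ and
$\gamma(y)=y-1$ for $y\geq2$. Set
$$v=\gamma\big(\log(|s'|^2/\kappa^2)\big),\qquad\zeta_\kappa=q'Ric+\ddb v .$$
The function $v$ is smooth and nonnegative, and $v$ and $dv$ vanish outside $E$.
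The form $\zeta_\kappa$ is nonnegative, because $0\leq\gamma'\leq1$ and
$\gamma''\geq0$. For large $T$ we have $v\leq L:=5l'\log T$ on $B_{T^2}$.

Let $\eta$ equal $1$ on $B_T$, $2-\log r/\log T$ on $B_{T^2}\setminus B_T$, and $0$
elsewhere. Put
$$
X=\int_E\sqrt{-1}\partial\eta\wedge\overline\partial\eta\wedge Ric^{n-1},\qquad
Y=\int_M\eta^2\sqrt{-1}\partial v\wedge\overline\partial v\wedge Ric^{n-1}.
$$
We have $|\nabla\eta|\leq1/(r\log T)$, and $B_{T^2}\setminus B_T$ is covered by at
most $A\log T$ dyadic annuli. So (\ref{E}) yields $X\leq A/\log T$. Integration by
parts and the Cauchy--Schwarz inequality give
$$
0\leq\int_M\eta^2v\,\zeta_\kappa\wedge Ric^{n-1}\leq q'L\int_MRic^n-Y+2L\sqrt{XY}.
$$
Therefore $Y\leq2q'L\int_MRic^n+4L^2X$, and so $XY\leq A(q'+l')^2$. Integrating by
parts once more,
$$
\int_M\eta^2\zeta_\kappa\wedge Ric^{n-1}\leq q'\int_MRic^n+2\sqrt{XY}\leq A(q'+l').
$$
Letting $T\to\infty$, we find $\int_M\zeta_\kappa\wedge Ric^{n-1}\leq A(q+l)$.

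As $\kappa\to0$, the functions $v+1+\log\kappa^2$ converge to $\log|s'|^2$ in
$L^1_{loc}$. By the Poincar\'e--Lelong formula, $\zeta_\kappa\to2\pi[s'=0]$ as
currents. The mass of a positive measure is lower semicontinuous under weak
convergence, and the proposition follows.\eop

\head{Corollary 3.2}We have $\dim P_{q,l}\leq A(q+l)^n$, with $A$ independent of $q$
and $l$. The field $\cal K$ is a finite extension of $\C(z_1,\dots,z_n)$.

\head{Proof.}Since $Ric>0$ near $x_0$, Lelong's inequality and Proposition 3.1 bound
the vanishing order at $x_0$ of a nonzero $s\in P_{q,l}$ by $A(q+l)$. Counting
Taylor coefficients gives the dimension bound.

Suppose $f_1,\dots,f_N\in\cal K$ are linearly independent over $\C(z)$. Write
$f_j=s_j/s_0$ with all $s_j$ in one $P_{q,l}$, and choose $l_0$ with all
$t_i\in P_{q_0,l_0}$. The $z_i$ are algebraically independent. Hence the products
of $s_1,\dots,s_N$ with the monomials of degree $d$ in $t_0,\dots,t_n$ are linearly
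independent over $\C$. Thus $Nd^n/n!\leq A\big(q+l+d(q_0+l_0)\big)^n$. Letting
$d\to\infty$ gives $N\leq n!A(q_0+l_0)^n$.\eop

To prove that $U$ is Stein we need an estimate on the unit disc $\D\subset\C$.

\head{Lemma 3.3}Let $A\geq1$, and let $u\geq0$ be a Lipschitz function on
$\overline\D$ with
$$\min u\leq A,\qquad\int_\D|\nabla u|^2\leq A,\qquad|\nabla u|\leq Ae^{Au}.$$
Then $u\leq C(A)$.

\head{Proof.}The function $e^{-Au}$ is $A^2$--Lipschitz. So each $w\in\overline\D$
has a neighborhood $S_w$ in $\overline\D$, of area at least $c(A)e^{-2Au(w)}$, on
which $e^{Au}$ is within a factor $2$ of $e^{Au(w)}$. Taking $w$ to be a minimum
point and using the Poincar\'e inequality, we get $\|u\|_{W^{1,2}(\D)}\leq C(A)$.
Trudinger's inequality (\cite{GT}, Theorem 7.15, applied to an extension of $u$)
then gives $\int_\D e^{3Au}\leq C(A)$. On the other hand,
$\int_{S_w}e^{3Au}\geq c(A)e^{Au(w)}$ for every $w$.\eop

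Let $V$ be a connected open subset of $U$. For $y\in V$, let $\delta_V(y)$ be the
radius of the largest ball about $z(y)$ on which $z|_V$ has a holomorphic inverse
through $y$. Equivalently, it is the largest number such that all shorter straight
segments from $z(y)$ lift to paths in $V$ starting at $y$. Oka's theorem for
Riemann domains (\cite{Ho}, Section 5.4) says that $V$ is Stein if and only if
$-\log\delta_V$ is plurisubharmonic, the constant $-\infty$ being allowed.

\head{Proposition 3.4}The manifold $U$ is Stein.

\head{Proof.}We first establish a continuity principle. Let $0<b\leq1$, and let
$\phi:[0,b)\times\overline\D\to U$ be a smooth map such that each
$\phi_\tau=\phi(\tau,\cdot)$ is holomorphic. Assume that $z\circ\phi$ has bounded
first derivatives and that $\phi([0,b)\times\partial\D)$ lies in a compact set
$Q\subset U$. We claim that the whole image of $\phi$ is relatively compact in $U$.

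The function $-\log|\sigma|^2$ is plurisubharmonic on $U$. By the maximum principle,
$|\sigma|\geq c$ on the image of $\phi$. By Stokes' theorem, the areas
$\int_\D\phi_\tau^*\omega$ and $\int_\D\phi_0^*\omega$ differ by the integral of
$\phi^*\omega$ over $[0,\tau]\times\partial\D$. This integral is bounded
independently of $\tau$, because $\omega\leq Cz^*\omega_0$ on $Q$. Hence the
functions $u_\tau=\log(r\circ\phi_\tau)$ have uniformly bounded Dirichlet integrals.
They are uniformly bounded on $\partial\D$, and (\ref{metric}) gives
$|\nabla u_\tau|\leq Ce^{mu_\tau}$. By Lemma 3.3, the image of $\phi$ lies in
$\{r\leq C,\ |\sigma|\geq c\}$. As $M$ is complete, this is a compact subset of
$U$, which proves the claim.

The rest is the classical argument of Hartogs. For a unit vector $\nu\in\C^n$, let
$\delta_\nu(y)$ be the largest radius for which the disc
$\lambda\mapsto z(y)+\lambda\nu$ lifts to $U$ through $y$. This function is lower
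semicontinuous. Let $y(w)$ be a holomorphic map from a neighborhood of
$\overline\D$ to $U$, and let $p$ be a polynomial with
$\delta_\nu(y(w))>|e^{-p(w)}|$ for $|w|=1$. For fixed $\theta\in\R$ consider
$$
(\tau,w)\longmapsto z(y(w))+\tau e^{\sqrt{-1}\theta-p(w)}\nu,
\qquad 0\leq\tau\leq1,\quad|w|\leq1 .
$$
This homotopy lifts to $U$ on $[0,1]\times\partial\D$, and for small $\tau$ on all of
$\overline\D$. If it lifts on $[0,b)\times\overline\D$, the claim shows that
$\delta_U$ is bounded below on the lift, so the lift continues up to and beyond
$\tau=b$. Thus the whole homotopy lifts. Since $\theta$ is arbitrary,
$\delta_\nu(y(w))\geq|e^{-p(w)}|$ on $\D$. It follows that $-\log\delta_\nu$ is
plurisubharmonic. The same then holds for the continuous function
$-\log\delta_U=\sup_\nu(-\log\delta_\nu)$, and Oka's theorem applies.\eop

\section*{\S4. Proof of the Main Theorem}
\setcounter{section}{4}\setcounter{equation}{0}

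We begin by embedding $U$ in an affine variety. Let $\cal A$ be the integral closure
of $\C[z_1,\dots,z_n]$ in $\cal K$. By Corollary 3.2, $\cal A$ is the coordinate
ring of an irreducible normal affine variety $Z$ with function field $\cal K$, and
$z$ defines a finite map $\pi:Z\to\C^n$.

The integral equation of an element $g\in\cal A$ gives $|g|\leq C(1+|z|)^m$, and so
$|t_0^mg|\leq C(\sum|t_i|)^m$. By Riemann's extension theorem, $t_0^mg$ is a
holomorphic section of polynomial growth. In particular $g$ is holomorphic on $U$.
For $g\neq0$ we fix such an $m$ and put
$$
\sigma_g=\sigma t_0^mg,\qquad U_g=\{\sigma_g\neq0\}=U\cap\{g\neq0\},\qquad
Z_g=Z\cap\{g\neq0\}.
$$
The section $\sigma_g$ has polynomial growth. The set $U_g$ is connected, and it is
Stein by Proposition 3.4.

Generators of $\cal A$ define a holomorphic map $F:U\to Z$ with $\pi\circ F=z$, so
$F$ is an immersion. Being normal, $Z$ is locally analytically irreducible, and its
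dimension is $n$. Hence $F$ is a local biholomorphism, and $\pi$ is \'etale at the
points of $F(U)$. Every element of $\cal K$ is the pull--back of a rational function
on $Z$. Since $\cal K$ separates points, $F$ is injective. We identify $U$ with the
open set $F(U)\subset Z$. We shall use repeatedly that a rational function which is
holomorphic near a smooth point is regular there.

To determine the boundary of $U$ in $Z$ we use the extension theorem in its original
form.

\head{Theorem 4.1}(Ohsawa--Takegoshi \cite{OT})\quad Let $X$ be a Stein manifold of
dimension $d$ and $\psi$ a plurisubharmonic function on $X$. Let $h$ be a
holomorphic function with $dh\neq0$ on $Y=\{h=0\}$. For every holomorphic
$(d-1)$--form $\beta$ on $Y$ for which the right side below is finite, there is a
holomorphic $d$--form $G$ on $X$ with $G=\beta\wedge dh$ along $Y$ and
$$
\Big|\int_X\frac{e^{-\psi}}{(1+|h|^2)^2}\,G\wedge\overline G\Big|
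\leq C\,\Big|\int_Ye^{-\psi}\beta\wedge\overline\beta\Big| ,
$$
where $C$ is an absolute constant.\eop

Call a function on $U_g$ {\it tame} if its modulus is at most $C(r^l/|\sigma_g|)^m$
for some $C,l,m$. Since $\sigma_g$ has polynomial growth, $r$ is tame, and sums and
products of tame functions are tame. The definition of $\sigma_g$ shows that
$1/|\sigma|$, $1/|t_0|$ and $1/g$ are tame. Hence the $z_i$ are tame, and so is
every element of ${\cal A}[1/g]$.

\head{Lemma 4.2}Let $\psi$ be a continuous plurisubharmonic function on $U_g$ such
that $e^\psi$ is tame. Then there are $f_1,\dots,f_N\in\cal K$, holomorphic on
$U_g$, with
$$e^\psi\leq|f_1|^2+\dots+|f_N|^2\qquad\hbox{on }U_g.$$

\head{Proof.}Let $W$ be the Hilbert space of holomorphic functions $f$ on $U_g$ with
$$\|f\|^2=\int_{U_g}|f|^2e^{-\psi}(1+|z|^2)^{-2n}\,z^*\omega_0^n<+\infty .$$
We have $(1+|z|^2)^{-2n}z^*\omega_0^n=|J|^2(\sum|t_i|^2)^{-2n}\omega^n$. By tameness
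there are integers $m,m'$, independent of $f$, such that
$$\int_{U_g}|fJ\sigma_g^m|^2r^{-m'}\omega^n\leq C\|f\|^2 .$$
A holomorphic section which is locally square--integrable near a hypersurface
extends across it. So $fJ\sigma_g^m$ is holomorphic on $M$, and by Lemma 2.3 it lies
in a space $P_{q,l}$ independent of $f$. Thus $W\subset\cal K$, and $W$ is finite
dimensional by Corollary 3.2.

Fix $y\in U_g$. For $0\leq d\leq n$, let $X_d\subset U_g$ be the closed submanifold
on which $z_i=z_i(y)$ for all $i>d$. Its canonical bundle is trivialized by
$dz_1\wedge\dots\wedge dz_d$. On the discrete set $X_0$ take the function equal to
$1$ at $y$ and to $0$ elsewhere. Extend it successively from $X_{d-1}$ to $X_d$ by
Theorem 4.1, with $h=z_d-z_d(y)$ and the weight
$\psi+2\sum_{i<d}\log(1+|z_i-z_i(y)|^2)$. Since
$1+|z_i-z_i(y)|^2\leq2(1+|z(y)|^2)(1+|z|^2)$, we obtain $f\in W$ with
$$f(y)=1,\qquad\|f\|^2\leq C(1+|z(y)|^2)^{2n}e^{-\psi(y)},$$
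where $C$ depends only on $n$. If $\{e_j\}$ is an orthonormal basis of $W$, then
$1\leq\|f\|^2\sum|e_j(y)|^2$. Hence $e^\psi\leq C(1+|z|^2)^{2n}\sum|e_j|^2$ on
$U_g$. Expanding the right side as a sum of squares proves the lemma.\eop

\head{Proposition 4.3}There is $g'\in\cal A$ such that $g'(x)\neq0$ and
$U_{g'}=Z_{g'}$.

\head{Proof.}Apply Lemma 4.2 to $\psi=-\log|\sigma|^2$ on $U$. The resulting
functions $f_j$ are regular at $x$. Choose $g\in\cal A$ with $g(x)\neq0$ such that,
on $Z_g$, the map $\pi$ is \'etale and all the $f_j$ are regular.

Let $\xi=(\xi_1,\dots,\xi_N)$ be generators of the algebra ${\cal A}[1/g]$, and put
$\Lambda=r+|\xi|$ on $U_g$. The functions $f_j$, $1/g$ and
$\partial\xi_j/\partial z_i$ are regular on $Z_g$, hence are polynomials in $\xi$.
Therefore
\begin{equation}\label{Lam}
|\sigma|^{-1}+|g|^{-1}+\sum_{i,j}\Big|\frac{\partial\xi_j}{\partial z_i}\Big|
\leq C\Lambda^m\qquad\hbox{on }U_g.
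\end{equation}
By (\ref{Lam}) and the completeness of $M$, the sublevel sets of $\Lambda$ are
compact in $U_g$. By (\ref{Lam}) and (\ref{metric}), along the lift of a Euclidean
segment of unit speed we have $|\Lambda'|\leq C\Lambda^m$. A lift starting at $y$
therefore stays in the compact set $\{\Lambda\leq2\Lambda(y)\}$, and continues to
exist, for a time at least $c\Lambda(y)^{-m}$. Thus
$$\delta_{U_g}\geq c\Lambda^{-m}.$$

The function $\psi=\max(-\log\delta_{U_g},0)$ is continuous, and it is
plurisubharmonic because $U_g$ is Stein. Since $\Lambda$ is tame, so is $e^\psi$. A
second application of Lemma 4.2 gives finitely many $h_j\in\cal K$, holomorphic on
$U_g$, with
\begin{equation}\label{bd}
1/\delta_{U_g}\leq\sum|h_j|^2 .
\end{equation}
Choose a multiple $g'$ of $g$ in $\cal A$ such that $g'(x)\neq0$ and all the $h_j$
are regular on $Z_{g'}$.

Suppose that points $y_i\in U_{g'}$ converge to $p\in Z_{g'}$. By (\ref{bd}),
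$\delta_{U_g}(y_i)\geq c>0$. Since $\pi$ is a local biholomorphism at $p$, the
lifted ball of radius $c$ about $y_i$ contains $p$ for large $i$. Hence
$p\in U_{g'}$. So $U_{g'}$ is a nonempty open and closed subset of the connected
manifold $Z_{g'}$, and the two coincide.\eop

We can now prove assertion (1). The point $x$ was arbitrary, and $\cal K$ does not
depend on it. So for every $x\in M$ there is a section $s_x$ in some $P_q$,
$q\geq1$, such that $V_x=\{s_x\neq0\}$ contains $x$ and is a smooth affine variety
with function field $\cal K$. The regular functions on $V_x$, or on any algebraic
Zariski open subset of it, are exactly the elements of $\cal K$ which are
holomorphic there.

Take finitely many points $x_1,\dots,x_N$. After passing to powers, the sections
$s_i=s_{x_i}$ have the same degree. The function $s_j/s_i$ is regular on $V_{x_i}$,
and $V_{x_i}\cap V_{x_j}$ is the set where it does not vanish. The algebraic
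structures therefore agree on the overlaps, and they make $M'=\bigcup_iV_{x_i}$ a
smooth scheme of finite type over $\C$. The $s_i$ are sections of the algebraic line
bundle with transition functions $s_j/s_i$. Their nonvanishing loci are affine and
cover $M'$. Such a line bundle is ample, so $M'$ is quasi--projective (\cite{G},
Sections 4.5 and 5.3). Countably many $V_x$ cover $M$, and (1) follows.

For (2) we use an argument of Demailly \cite{D2}. Suppose that the even Betti
numbers are finite; note that $b_{2n}=0$. Let $M'$ be a nonempty union as above, and
suppose that the analytic set $S=M\setminus M'$ has dimension $p\geq0$. Then
$H^{2(n-p)}(M,M';\R)\cong\R^I$, where $I$ is the set of $p$--dimensional irreducible
components of $S$. In the exact sequence
$$H^{2(n-p)-1}(M',\R)\longrightarrow H^{2(n-p)}(M,M';\R)\longrightarrow
H^{2(n-p)}(M,\R)$$
the first term is finite dimensional because $M'$ is quasi--projective, and the last
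by assumption. Hence $I$ is finite. Adding to $M'$ one set $V_x$ for a point $x$ of
each of these components lowers the dimension of $S$. After at most $n$ steps
$M'=M$, so $M$ is quasi--projective with function field $\cal K$. Conversely, every
quasi--projective variety has finite Betti numbers.

By Hironaka's theorem we may write $M=\overline M\setminus D$, with $\overline M$
smooth projective and $D$ a simple normal crossing divisor. Suppose that
$K_{\overline M}+D$ is pseudo--effective. Choose an effective divisor $D'$ such that
$D+D'$ is very ample, and let $H$ be a general member of $|D+D'|$. Then $D+H$ has
simple normal crossings, and some $g\in\cal K$ has divisor $D+D'-H$. Write
$g=s_1/s_2$ with $s_1,s_2\in P_{q,l}$. The section $s_2$ vanishes along $H\cap M$.

Fix an integer $N>\max(2q,4l)$. The divisor $N(K_{\overline M}+D)+H$ is big. So for
some $j\geq1$ there is a nonzero rational section $\beta$ of $K_{\overline M}^{jN}$
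with poles bounded by $jND+jH$. Then $\tau=(s_1s_2)^j\beta$ is a nonzero holomorphic
section of $K^{j(N-2q)}$ on $M$. As $R\geq0$, the Bochner formula gives
$\triangle\log(|\tau|^2+\epsilon)\geq0$. Hence $f=|\tau|^{2/(jN)}$ is a decreasing
limit of smooth nonnegative subharmonic functions, and it satisfies the inequality
of Lemma 2.2 on every ball. Now
$$f\,\omega^n=|s_2|^{4/N}\cdot|g|^{2/N}|\beta|^{2/(jN)}\omega^n .$$
The measure $|g|^{2/N}|\beta|^{2/(jN)}\omega^n$ does not depend on the metric. In
local coordinates on $\overline M$ in which $H=\{w_0=0\}$ and $D=\{\prod w_i=0\}$,
its density is at most $C|w_0|^{-4/N}\prod|w_i|^{2/N-2}$, where factors belonging to
absent components are omitted. So this measure is finite, and
$$\int_{B_T}f\,\omega^n\leq CT^{4l/N}=o(T).$$
Lemma 2.2 and (\ref{vol}) force $f\equiv0$, a contradiction. Thus
$K_{\overline M}+D$ is not pseudo--effective. Neither then is $K_{\overline M}$, and
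$\overline M$ is uniruled by \cite{BDPP}. This proves (2).

Finally, let $n=2$ and $H_1(M,\Z)=H_2(M,\Z)=0$. By (2), $M$ is a smooth
quasi--projective surface of logarithmic Kodaira dimension $-\infty$. Since $Ric>0$,
the Cheeger--Gromoll splitting theorem shows that $M$ has one end. Hence
$H_3(M,\Z)\cong H^1_c(M,\Z)$ injects into $H^1(M,\Z)=0$, and $M$ is acyclic. A
smooth acyclic algebraic surface is affine \cite{F2}. If its logarithmic Kodaira
dimension is $-\infty$, it is isomorphic to $\C^2$, by the characterization of the
affine plane due to Fujita \cite{F1} and Miyanishi--Sugie \cite{MS}. This proves (3)
and finishes the proof of the Main Theorem.\eop

\end{document}
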